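\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\fn}{\mathfrak n}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}

\title[Kaplan--Yorke formula for NLS]{The Kaplan--Yorke formula for nonlinear Schr\"odinger equations with bounded degenerate noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
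We determine the dimension of the sample measures of locally damped nonlinear Schr\"odinger equations on the circle, driven by a bounded random force on two Fourier modes. If the top Lyapunov exponent is non-zero, these measures are exact dimensional and satisfy the Kaplan--Yorke formula. The linearized flow is not compact, and the formula is proved also when the last exponent it involves lies in the essential spectrum. The proof rests on a general criterion, which combines the asymptotic compactness of linearization from \cite{CXZ} with approximate controllability of pairs of solutions.
\end{abstract}

\maketitle

\section{Introduction}

Kaplan and Yorke conjectured that the dimension of a typical chaotic attractor is determined by its Lyapunov exponents \cite{KY,FKYY}. One inequality holds in great generality, and it underlies the classical upper bounds for attractors of dissipative PDEs. The opposite inequality fails for special systems and is much harder. Ledrappier and Young \cite{LY} proved it for compositions of sufficiently random diffeomorphisms of a compact manifold. This paper proves it for a dispersive PDE.

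Two features of a weakly damped dispersive equation take it outside the finite-dimensional theory. First, the difference of two nearby solutions may live at arbitrarily high frequencies, where a degenerate noise hardly affects it. Second, all high frequencies are damped at the same rate. The Lyapunov exponents therefore converge to a finite value, the essential spectrum, and there may be no spectral gap at the index selected by the formula.

To treat exponential mixing, Chen, Xiang and Zhang \cite{CXZ} introduced the {\it asymptotic compactness of linearization}: the derivative of the flow is a compact operator plus a contraction. We show that a two-sided form of this property also determines the dimension.

\subsection{Main result}
On $\T=\R/2\pi\Z$, and for an odd integer $p\ge3$, consider
\begin{equation}\label{NLS}
iu_t+u_{xx}+ia(x)u=|u|^{p-1}u+\eta(t,x).
\end{equation}
Let $\cH=\operatorname{span}_{\mathbb C}\{1,e^{ix}\}$ and $E=L^2(0,1;\cH)$, both regarded as real Hilbert spaces. Following \cite{KNS}, call $\zeta\in E$ {\it observable} if the only Lipschitz map $g\colon[0,1]\to\cH$ for which $\langle\zeta(t),g(t)\rangle$ agrees a.e.\ with a continuous function is $g=0$. We work in the setting of \cite{CXZ}.

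\begin{itemize}
\item[$(\mathbf{S1})$] (Localized damping) The function $a\ge0$ is smooth, and $\alpha:=\frac1{2\pi}\int_\T a>0$.
\item[$(\mathbf{S2})$] (Two-mode noise) The restrictions $\eta_n$ of $\eta$ to $[n-1,n)$, $n\in\Z$, are independent copies of $\sum_jb_j\xi_j\mathsf e_j$. Here $(\mathsf e_j)$ is an orthonormal basis of $E$, $b_j>0$, $\sum b_j^2<\infty$, and the $\xi_j$ are independent, with Lipschitz densities supported in $[-1,1]$ and positive at $0$. Almost every realization is bounded and observable.
\end{itemize}
Random Haar series whose coefficients at level $j$ have size $j^{-q}$, $q>1$, satisfy $(\mathbf{S2})$; see \cite[Section 5.2]{KNS}.

By \cite{CXZ}, the Markov chain $u(n)$ has a unique invariant measure $\mu$ on $H^1(\T)$. For a realization $\omega=(\eta_n)_{n\in\Z}$, let $\varphi^{s,t}_\omega$ be the solution map from time $s$ to time $t$. The {\it sample measure}
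\[\mu_\omega=\lim_{T\to\infty}(\varphi_\omega^{-T,0})_*\mu\]
is the law of the stationary solution at time $0$, given the force. Let $\sigma_i(A)=\inf\{\|A-B\|:\operatorname{rank}B<i\}$ denote the singular values of a real-linear operator $A$. By Kingman's theorem, the {\it Lyapunov exponents}
\[\lambda_i=\lim_{n\to\infty}\frac1n\log\sigma_i\big(D\varphi_\omega^{0,n}(u)\big),\qquad i\ge1,\]
exist and are constant for almost every $\omega$ and $\mu$-almost every $u$. We shall see that they decrease to $-\alpha$. Put $L_n=\lambda_1+\dots+\lambda_n$ and $L_0=0$. The {\it Kaplan--Yorke dimension} is
\begin{equation}\label{KY}
D=n+\frac{L_n}{|\lambda_{n+1}|},\qquad n=\max\{j\ge0:L_j\ge0\}.
\end{equation}

\begin{maintheorem}
Assume $(\mathbf{S1})$, $(\mathbf{S2})$ and $\lambda_1\ne0$. Then, for almost every $\omega$ and $\mu_\omega$-almost every $u$,
\[\lim_{r\to0}\frac{\log\mu_\omega(B_{H^1}(u,r))}{\log r}=D.\]
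\end{maintheorem}

\begin{remark}
There is no condition on the size of the damping or of the noise, and exponents other than $\lambda_1$ may vanish. If exactly $k$ exponents exceed $-\alpha$ and $L_k>0$, the formula reads $D=k+L_k/\alpha$. The second term, which need not be less than one, is then carried by the essential spectrum. In all cases, the mass distribution principle shows that $\supp\mu_\omega$ has Hausdorff dimension at least $D$.
\end{remark}

\begin{remark}
As in \cite{LY}, the theorem does not determine the sign of $\lambda_1$, and we do not prove that $\lambda_1>0$ for any particular damping and noise. If $\lambda_1<0$, the dimension is zero. If $\lambda_1=0$, we prove only that the upper limit is at most $D$.
\end{remark}

\subsection{Strategy and ingredients}

\subsubsection{A dimension criterion based on asymptotic compactness}
The Main Theorem follows from an abstract statement, Theorem~\ref{criterion}. The lower bound requires that two independent samples of $\mu_\omega$ be $r$-close with probability at most about $r^D$. We follow such a pair back to the last time at which its distance was macroscopic. These macroscopic pairs form a compact set, so that qualitative controllability is enough there, and no frequency control on small differences is needed.

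Asymptotic compactness enters three times. It bounds the number of distinguishable orbits, it provides invariant cones, and, applied to the inverse flow, it shows that contraction faster than $e^{-\alpha t}$ is superexponentially unlikely.

\subsubsection{Deterministic NLS: averaging and control of pairs}
We verify two properties of the equation. The linearized flow is $e^{-\alpha}$ times an isometry, up to a compact operator (Proposition~\ref{propAC}). Also, one and the same two-mode control moves two distinct solutions independently, to first order (Proposition~\ref{proppair}). The second property combines the saturation argument of \cite{CXZ} with unique continuation.

\subsection{Related literature}

\subsubsection{Dimension and exponents}
The upper bound for invariant measures is due to Ledrappier \cite{Led}, and to Thieullen \cite{Th92} in infinite dimensions. Upper bounds for attractors were obtained by Constantin and Foias \cite{CF} for the Navier--Stokes system, by Ghidaglia \cite{Gh} for damped NLS, and by Debussche \cite{De} for random systems.

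The closest earlier result is the finite-dimensional formula of Ledrappier and Young \cite{LY}; see also \cite{LX}. The idea of imposing non-degeneracy on the two-point motion comes from \cite{LY}. Our volume estimates on transversal discs, with radii depending on return times, follow Ma\~n\'e \cite{Ma}. Decomposing according to a separation time is familiar from self-affine sets \cite{JPS}. The relation between entropy and exponents in infinite dimensions is studied in \cite{LS,BY}. To our knowledge, a lower bound matching \eqref{KY} was not known for any dispersive equation.

\subsubsection{Randomly forced PDEs}
The controllability approach to bounded degenerate noise was developed in \cite{KNS}. Mixing without smoothing was proved in \cite{CXZZ,CXZ} for NLS on the circle, and recently for KdV, wave and three-dimensional Schr\"odinger equations \cite{KdV,LiuLu,LLS}. For the Navier--Stokes system with non-degenerate noise, unique ergodicity of the projective process is established in \cite{LLL,PR}. These works do not address the dimension of sample measures.

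\subsection{Organization}
Section~\ref{secRDS} states and proves the criterion. Sections~\ref{secAC} and~\ref{seccontrol} treat the linearized equation and the control of pairs. The Main Theorem is deduced in Section~\ref{secNLS}. The Appendix contains a unique continuation lemma.

\subsection{Notation and convention}
All Hilbert spaces are real. For functions on $\T$ we write $\langle f,g\rangle=\operatorname{Re}\int f\bar g$, extended to distributions by duality. The symbol $\Leb$ denotes Lebesgue measure on a Euclidean space, and $s^+=\max\{s,0\}$.

\section{Dimension of random dynamical systems}\label{secRDS}

\subsection{A general criterion}
Let $X,E$ be separable Hilbert spaces, with $X$ infinite-dimensional. Let $S\colon X\times E\to X$ be smooth, with derivatives of order at most two bounded on bounded sets. Let $\eta_n$ be i.i.d., with law $\ell$ of compact support $K\subset E$. Suppose that the chain $x_n=S(x_{n-1},\eta_n)$ has an ergodic invariant measure $\mu$ with compact support $Y$. Then $S(Y\times K)\subset Y$.

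A {\it path} is a sequence $\bx=(x_n,\eta_n)_{n\in\Z}$ in $Y\times K$ that satisfies the recursion. The law $\PP$ of the stationary path is ergodic under the shift. We write $\varphi^n$ for an $n$-step map, and $A_n=D\varphi^{0,n}_\omega(x_0)$. The objects $\mu_\omega,\lambda_i,L_n,D$ are defined as in the introduction. By martingale convergence, $\mu_\omega$ is the conditional law of $x_0$ given $\omega$.

\begin{itemize}
\item[$(\mathbf{H1})$] {\bf Reversibility.} The operator $D_xS$ is invertible on $Y\times K$, and $\|S(x,\zeta)-S(y,\zeta)\|\ge c\|x-y\|$ for $x,y\in Y$, $\zeta\in K$, with $c>0$.
\item[$(\mathbf{H2})$] {\bf Two-sided asymptotic compactness of linearization.} There is $\alpha>0$ such that $(D_xS)^*D_xS-e^{-2\alpha}\mathrm{Id}$ is compact at every point of $Y\times K$.
\item[$(\mathbf{H3})$] {\bf Approximate controllability of pairs.} For $\ell$-almost every $\zeta$, and all $x\ne y$ in $Y$, the operator $g\mapsto(D_\zeta S(x,\zeta)g,D_\zeta S(y,\zeta)g)$ has dense image in $X\times X$. Also, $D_\zeta S(x,\zeta)$ has dense image for all $x\in Y$.
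\item[$(\mathbf{H4})$] {\bf Decomposability.} We have $\eta_n=\sum_jb_j\xi_{jn}\mathsf e_j$, with an orthonormal basis $(\mathsf e_j)$ of $E$, constants $b_j>0$, and independent $\xi_{jn}\in[-1,1]$ with bounded densities.
\end{itemize}

\begin{theorem}\label{criterion}
Under $(\mathbf{H1})$--$(\mathbf{H4})$, the exponents $\lambda_i$ decrease to $-\alpha$, and almost surely
\begin{equation}\label{upper}
\limsup_{r\to0}\frac{\log\mu_\omega(B(x_0,r))}{\log r}\le D.
\end{equation}
If $\lambda_1\neq0$, the limit exists and equals $D$.
\end{theorem}

Fix $C_0\ge\max\{1,\alpha\}$ such that, for every $n\ge1$ and all noises in $K$:
\begin{itemize}
\item the first two derivatives of $\varphi^n$ are bounded by $e^{C_0n}$ on $B(x,e^{-C_0n})$, for $x\in Y$;
\item $\|A_n^{-1}\|\le e^{C_0n}$, and $\|\varphi^nx-\varphi^ny\|\ge e^{-C_0n}\|x-y\|$ for $x,y\in Y$.
\end{itemize}

We use the multiplicative ergodic theorem for injective quasi-compact cocycles \cite{Ru,Th87,LL,Bl} in the following form. If $\lambda_k>\lambda_{k+1}$, there is a measurable invariant splitting $X=F\oplus W$, with $\dim F=k$ and bounded projections $\pi_F,\pi_W$, such that almost surely
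\begin{equation}\label{MET}
\tfrac1n\log\|A_n|_W\|\to\lambda_{k+1},\quad
\tfrac1n\log\|(A_n|_F)^{-1}\|\to-\lambda_k,\quad
\tfrac1n\log|\det A_n|_F|\to L_k.
\end{equation}
The cocycle $(A_n^*)^{-1}$ satisfies $(\mathbf{H2})$ with $-\alpha$ in place of $\alpha$, so its exponents decrease to $\alpha$. Hence, for each $\eps>0$, there is a measurable subspace $W'$ of finite codimension with
\begin{equation}\label{MET2}
\limsup_{n\to\infty}\tfrac1n\log\|(A_n^*)^{-1}|_{W'}\|<\alpha+\eps\quad\text{almost surely}.
\end{equation}

\subsection{Overview of proof}
The upper bound is a covering argument (Section~\ref{seccover}). For the lower bound, take two points at macroscopic distance, apply one step of noise, and suppose that they stay close for a time $m$ and end within distance $r$. We show that this has probability at most about $r^D$ (Section~\ref{sectwo}).

Above the essential spectrum, we count the possible orbits of the first point and estimate volumes in the product system. This count is not available for rates beyond $\alpha$. There we compare the differences of two pairs, using covectors from $W'$.

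These estimates need the separation to occur at a time when the orbit is well behaved. The other times are rare, and the positions at those times can be recorded with little information. This allows us to discard the pairs that separate there (Section~\ref{secend}).

\subsection{Covering via asymptotic compactness}\label{seccover}
By $(\mathbf{H2})$, the essential norm of $A_n$ is $e^{-\alpha n}$, so $\lambda_i\ge-\alpha$. Moreover, $\sigma_i(D_xS)$ decreases to $e^{-\alpha}$, uniformly on $Y\times K$ by Dini's theorem. Given $R\in(0,\alpha)$, there is thus $k_0$ with $\|\wedge^{k_0}D_xS\|\le e^{-k_0(R+\alpha)/2}$. Submultiplicativity gives
\begin{equation}\label{tail}
\sigma_{k_0}(A_n)\le e^{-n(R+\alpha)/2}.
\end{equation}
In particular $\lambda_i\to-\alpha$. Put $P(R)=\sum_i(\lambda_i+R)^+$.

\begin{lemma}\label{cover}
Let $R\in(0,\alpha)$. There is $C_R$ and, for each large $N$, an integer-valued Borel function $1\le\fn\le e^{C_RN}$ of $(x_0,\eta_1,\dots,\eta_N)$, such that $N^{-1}\log\fn\to P(R)$ almost surely and the following holds. Fix the noise, $n\ge1$, and a Borel set $Z\subset Y$ of diameter at most $\varrho\le e^{-3C_0N}$. Then $Z$ has a finite partition into sets $Q$ such that
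\[\operatorname{diam}\varphi^{jN}Q\le\varrho e^{-RjN}\quad(0\le j\le n),\qquad
\sum_Q\,\sup_{x\in Q}\prod_{j=0}^{n-1}\fn_j(x)^{-1}\le1,\]
where $\fn_j(x)$ is the value of $\fn$ on the $j$-th block of length $N$ of the orbit of $x$.
\end{lemma}

\begin{proof}
By \eqref{tail}, for large $N$ the image of the unit ball under $A_N$ lies within $e^{-RN}/8$ of an ellipsoid with semi-axes $\sigma_i(A_N)$, $i<k_0$. It is therefore covered by
\[\fn=\Big\lceil C(k_0)\prod_{i\le k_0}\max\{1,e^{RN}\sigma_i(A_N)\}\Big\rceil\]
balls of radius $e^{-RN}/4$. Linearize $\varphi^N$ at a point of $Z$ where $\fn$ is least. The remainder is at most $e^{C_0N}\varrho^2\le\varrho e^{-RN}/4$. Thus $Z$ splits into at most $\min_Z\fn$ sets whose images have diameter at most $\varrho e^{-RN}$. Now iterate. The sum in the statement does not increase at any step.
\end{proof}

Applying the lemma with $R=\alpha/2$ and one fixed $N$, we find constants $d\ge1$ and $c_0>0$ such that, for all noises,
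\begin{equation}\label{box}
\varphi^t(Y)\text{ is covered by at most $\theta^{-d}$ sets of diameter at most $\theta$, if }e^{-c_0t}\le\theta\le1/2.
\end{equation}

\begin{proof}[\rm\bf Proof of \eqref{upper}]
Split $Y$ into finitely many sets of diameter at most $\varrho=e^{-3C_0N}$. For fixed $\omega$, apply Lemma~\ref{cover} to each of them, starting at time $-nN$. Let $Q$ be the atom containing $x_{-nN}$. The conditional probability that $\PP(Q\mid\omega)<n^{-2}\prod_j\fn_j^{-1}$ is at most $C_Nn^{-2}$. Since $\varphi^{nN}Q$ has diameter at most $\varrho e^{-RnN}$, the Borel--Cantelli lemma gives
\[\mu_\omega\big(B(x_0,2\varrho e^{-RnN})\big)\ge n^{-2}\prod_{j<n}\fn_j^{-1}\]
for all large $n$. By Birkhoff's theorem, the left side of \eqref{upper} is at most a conditional expectation of $(RN)^{-1}\log\fn$. As $N\to\infty$, this tends to $P(R)/R$ in $L^1$. Finally, $P(R)/R\to D$ as $R$ increases to the number $|\lambda_{n+1}|$ in \eqref{KY}.
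\end{proof}

This proves the theorem if $\lambda_1\le0$. From now on, $\lambda_1>0$.

\subsection{Good times and invariant cones}
Let $\lambda_*=\lambda_{\lceil D\rceil}<0$, and put
\[k_-=\#\{i:\lambda_i>\lambda_*\},\qquad k_+=\#\{i:\lambda_i\ge\lambda_*\},\qquad L=L_{k_-}=(D-k_-)|\lambda_*|>0.\]
Set $\mathcal K=\{k_-,k_+\}$ if $\lambda_*>-\alpha$, and $\mathcal K=\{k_-\}$ if $\lambda_*=-\alpha$. Each $k\in\mathcal K$ has a splitting \eqref{MET}. We omit $k$ from the notation for $F$ and $W$.

We choose parameters in the following order. Let $C_1=10C_0$. Let $\eps>0$ be small compared with $\alpha$, $c_0$, $L$, $|\lambda_*|$ and the gaps $\lambda_k-\lambda_{k+1}$, $k\in\mathcal K$. Put $R=|\lambda_*|-2\eps$, so that $P(R)=L+k_-R$. Choose $\beta\in(0,1/5)$ and an integer $M$ with
\begin{equation}\label{params}
\beta(C_R+8dC_1)\le\eps,\qquad \eps M\ge P(R)+3\eps+C_0D.
\end{equation}
Finally take $N$ large, and put $\delta=e^{-C_1N}$ and $\theta_0=e^{-\eps N}/20$. {\it From now on, times are multiples of $N$}, except for the time $-1$ in (R2) below. Constants $C$ may depend on all these parameters, while constants in $O(\eps)$ do not.

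Time $0$ is {\it good} for a path if $\fn\le e^{N(P(R)+\eps)}$ and, for $k\in\mathcal K$ and all $t\ge N$,
\begin{gather*}
\|\pi_F\|,\|\pi_W\|\le e^{\eps N},\qquad\|A_t|_W\|\le e^{(\lambda_{k+1}+\eps)t},\qquad\|(A_t|_F)^{-1}\|\le e^{-(\lambda_k-\eps)t},\\
|\det A_t|_F|\ge e^{(L_k-\eps)t},\qquad\|(A_t^*)^{-1}|_{W'}\|\le e^{(\alpha+\eps)t}.
\end{gather*}
The probability of this event tends to one as $N\to\infty$. Good times in general are defined by shifting the path, and the other times are called {\it bad}. For a good time $t$, let $t'$ be the next good time and put
\[\rho_t=e^{-C_1(t'-t)}\le\delta.\]
Given a path for which $0$ and $m$ are good, we say that a point $y$ {\it follows} it if $\|\varphi^ty-x_t\|\le4\rho_t$ for every good $t\in[0,m)$. Here $y$ is driven by the noise of the path.

\begin{lemma}\label{cones}
Let $k\in\mathcal K$, and let $0$ and $m$ be good for $\bx$.
\begin{itemize}
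\item[(a)] If $y,\tilde y$ follow $\bx$ and $d_t=\varphi^ty-\varphi^t\tilde y$, then at each good $t\in[0,m]$,
\[\|d_t\|\le2e^{\eps N}\big(e^{(\lambda_{k+1}+2\eps)t}\|d_0\|+e^{-(\lambda_k-2\eps)(m-t)}\|d_m\|\big).\]
\item[(b)] Let $q\in\{1,2\}$, and let $\mathsf p$ be a smooth map from a ball in $\R^{qk}$ to $X^q$, with $D\mathsf p$ everywhere within $2\theta_0$ of a fixed linear isometry onto $F^q$. Let $Z$ be a Borel subset of the ball, on which all components of $\mathsf p$ follow $\bx$. Put $\Phi=\pi_F\circ\varphi^m\circ\mathsf p$, applied componentwise, with $\pi_F$ taken at time $m$. Then
\[\Leb Z\le Ce^{-q(L_k-2\eps)m}\Leb\Phi(Z).\]
\end{itemize}
\end{lemma}

\begin{proof}
Consider one step from a good time $t$ to $t'$, and put $n=t'-t$. Let $A$ be the derivative of this step along $\bx$. On the ball $B(x_t,4\rho_t)$, the derivative and its averages over segments differ from $A$ by at most $4e^{-9C_0n}$. Let $\tilde A$ act on $X^q$ by such operators in each component. For $v=f+w\in F^q\oplus W^q$, the components of $\tilde Av=f'+w'$ satisfy
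\[\|f'-Af\|,\ \|w'-Aw\|\le8e^{-8C_0n}\max\{\|f\|,\|w\|\}.\]
For large $N$, this has the following consequences.
\begin{itemize}
\item The cone $\{\|w\|\le\|f\|\}$ is preserved, and on it $\|f'\|\ge e^{(\lambda_k-2\eps)n}\|f\|$.
\item Outside the cone, $\|w'\|\le e^{(\lambda_{k+1}+2\eps)n}\|w\|$.
\item On any $qk$-plane in the cone, $f\mapsto f'$ has determinant at least $e^{q(L_k-2\eps)n}$ in absolute value.
\end{itemize}
For (a), if $d_t$ is in the cone, apply the first property from $t$ to $m$. Otherwise all earlier differences are outside the cone, and we apply the second from $0$ to $t$.

For (b), the tangent planes and secants of $\mathsf p$ lie in the cone, and $\pi_FD\mathsf p$ has singular values at least $9/10$. The first property makes $\Phi$ injective on $Z$. The third bounds its Jacobian from below there. The change of variables formula concludes the proof.
\end{proof}

We next single out the times at which the noise can be used. Consider injective linear maps $h\colon\R^n\to E$ with range in the span of finitely many $\mathsf e_j$. Given a path and $y\in Y$, let $y_{-1}=\varphi_\omega^{-N,-1}y$ and
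\begin{equation}\label{disc}
\mathsf p(z)=\big(S(x_{-1},\eta_0+hz),\,S(y_{-1},\eta_0+hz)\big).
\end{equation}
Fix a finite family $\mathfrak h$ of such maps. Time $0$ is {\it ready} if the following two conditions hold.
\begin{itemize}
\item[(R1)] For each $n\ge1$, at most $\beta n$ of the times $0,N,\dots,(n-1)N$ are bad.
\item[(R2)] For each $y\in Y$ with $\|y-x_{-N}\|\ge\delta$ and each $k\in\mathcal K$, some $h\in\mathfrak h$ makes $D\mathsf p(0)$ be within $\theta_0$ of an isometry $\R^{2k}\to F\times F$. Another makes it be within $\theta_0$ of an isometric embedding $\R^M\to\{0\}\times W'$. Finally, some $h\in\mathfrak h$ makes $D_\zeta S(x_{-1},\eta_0)h$ be within $\theta_0$ of an isometry $\R^{k_-}\to F$.
\end{itemize}
By the maximal ergodic inequality, (R1) fails with probability at most $\beta^{-1}\PP(0\text{ is bad})$. For (R2), note that $y_{-1}\ne x_{-1}$ by $(\mathbf{H1})$. By $(\mathbf{H3})$, for almost every path and every $y$, suitable maps $h$ exist in a fixed countable dense family. The conditions are open in $y$, which ranges over a compact set, so finitely many maps suffice for each path. Taking first $N$ and then $\mathfrak h$ large, we obtain
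\begin{equation}\label{ready}
\PP(0\text{ is not ready})\le\eps\beta/2.
\end{equation}
If $0$ is ready, then it is good, and (R1) gives
\begin{equation}\label{gaps}
t'-t\le N+4\beta t\quad\text{for all good }t\ge0.
\end{equation}

\subsection{The two-point estimate}\label{sectwo}
Fix the path up to time $-N$, and $y\in Y$ with $\|y-x_{-N}\|\ge\delta$. Drive $y$ from time $-N$ by the same noise, and put $v_t=y_t-x_t$. For $m\ge0$ and $r\in(0,1]$, let $\mathcal E(m,r)$ be the event that
\[0\text{ is ready},\quad m\text{ is good},\quad\|v_t\|\le2\rho_t\text{ for all good }t\in[0,m),\quad\|v_m\|\le r.\]

\begin{proposition}\label{twopoint}
Uniformly in the past and in $y$, the conditional probability of $\mathcal E(m,r)$ satisfies
\begin{align}
\PP(\mathcal E(m,r))&\le Ce^{O(\eps)m}r^ke^{-L_km}\qquad(k\in\mathcal K),\label{tp1}\\
\PP(\mathcal E(m,r))&\le Ce^{O(\eps)m}r^D.\label{tp2}
\end{align}
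\end{proposition}

\begin{proof}
{\it Step 1: reduction to pieces.} Condition on all the noise except $\eta_0$. Fix one of the requirements on $D\mathsf p(0)$ in (R2), and split the event according to a map $h\in\mathfrak h$ that meets it. By $(\mathbf{H4})$, the coordinates of $\eta_0$ involved in $h$ have a bounded density with bounded support. By Fubini's theorem, it suffices to bound the Lebesgue measure of the set of $z$, in a ball of fixed small radius, for which the event holds with noise $\zeta+hz$. The bound must be uniform in $\zeta$. We choose the radius so that $D\mathsf p$ varies by at most $\theta_0$ on the ball, and $x_0(z)$ by at most $\delta$.

Split this set according to the set of good times in $[0,m]$, which has at most $2^{m/N}\le e^{\eps m}$ values. Split it further according to the atom of Lemma~\ref{cover}, with $\varrho=\delta$, that contains $x_0(z)$. By (R1) and \eqref{params}, $\prod_j\fn_j\le e^{(P(R)+2\eps)m}$ on the event. So at most that many atoms occur, and we obtain at most
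\begin{equation}\label{pieces}
e^{(P(R)+3\eps)m}
\end{equation}
pieces. Fix a piece $Z$ and a point $z_0\in Z$. For $z\in Z$,
\begin{equation}\label{tube}
\|x_t(z)-x_t(z_0)\|\le\delta e^{-Rt}\qquad(0\le t\le m).
\end{equation}
At good $t<m$ this is at most $\rho_t$, by \eqref{gaps} and $4\beta C_1\le R$. The numbers $\rho_t$ are the same for all $z\in Z$. Hence both $x_0(z)$ and $y_0(z)$ follow the path of $z_0$. Below, $F$, $W'$ and $A_t$ refer to that path.

\smallskip
{\it Step 2: proof of \eqref{tp1}.} Use the requirement with target $F\times F$, and apply Lemma~\ref{cones}(b) with $q=2$. The first component of $\Phi(Z)$ lies in a ball of radius $Ce^{-Rm}$, and the two components differ by at most $Cr$. Thus
\[\Leb Z\le Ce^{-2(L_k-2\eps)m}e^{-kRm}r^k.\]
Multiply by \eqref{pieces}. Since $P(R)-kR=L_k+2\eps(k-k_-)$, we obtain \eqref{tp1}.

\smallskip
{\it Step 3: proof of \eqref{tp2}, except for fast contraction.} If $\lambda_*>-\alpha$, write $D=sk_-+(1-s)k_+$ with $s\in[0,1]$. Then $sL_{k_-}+(1-s)L_{k_+}=0$, and \eqref{tp2} is a geometric mean of the two bounds \eqref{tp1}.

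Now let $\lambda_*=-\alpha$ and $k=k_-$, so that $L_k=(D-k)\alpha$. If $r\ge e^{-(\alpha+2\eps)m}$, then $e^{-L_km}\le r^{D-k}e^{O(\eps)m}$, and \eqref{tp2} again follows from \eqref{tp1}. In the remaining case we shall prove
\begin{equation}\label{fast}
\PP(\mathcal E(m,r))\le Ce^{-C_0Dm}\qquad\text{if }r<e^{-(\alpha+2\eps)m}.
\end{equation}
This suffices, because the event is empty unless $r\ge\delta e^{-C_0(m+N)}$.

\smallskip
{\it Step 4: proof of \eqref{fast}.} We may assume $e^{-4\eps m}\le\delta$, so that $r\le\delta e^{-Rm}$. Use the requirement with target $\{0\}\times W'$. For $z\in Z$, put
\[w_t=v_t(z)-v_t(z_0),\qquad\Delta_t=\|x_t(z)-x_t(z_0)\|+\|y_t(z)-y_t(z_0)\|.\]
We have $\Delta_0\le2|z-z_0|$ and $\Delta_m\le4e^{-Rm}$. Also $\lambda_{k+1}+2\eps=-R$, and $g:=\lambda_k-2\eps+R>\eps$. Lemma~\ref{cones}(a) gives, at good times,
\[\|v_t(z)\|,\ \|v_t(z_0)\|\le6e^{\eps N}\delta e^{-Rt},\qquad\Delta_t\le8e^{\eps N}e^{-Rt}\big(|z-z_0|+e^{-g(m-t)}\big).\]
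Let $\varphi$ be the step from $t$ to $t'$. Write $v_{t'}=\varphi(x_t+v_t)-\varphi(x_t)$, and change first $v_t$ and then $x_t$ from their values at $z_0$ to those at $z$. This yields $w_{t'}=D\varphi(x_t(z_0))w_t+e_t$, where
\[\|e_t\|\le2e^{C_0(t'-t)}\big(\|v_t(z)\|+\|v_t(z_0)\|\big)\Delta_t.\]
For a unit vector $\xi\in W'$, put $\xi_t=(A_t^*)^{-1}\xi$. Then $\|\xi_t\|\le e^{(\alpha+\eps)t}$ and
\[\langle w_0,\xi\rangle=\langle w_m,\xi_m\rangle-\sum_{t<m\text{ good}}\langle e_t,\xi_{t'}\rangle.\]
The first term is at most $2e^{-\eps m}$. By \eqref{gaps} and \eqref{params}, $e^{(C_0+\alpha+\eps)(t'-t)}\le e^{3C_0N+\eps t}$. Moreover $\alpha+2\eps-2R\le-\alpha/2$. Therefore, for large $N$, the sum is bounded by
\[200\,\delta e^{(3C_0+2\eps)N}\sum_{t<m}e^{-\alpha t/2}\big(|z-z_0|+e^{-g(m-t)}\big)\le\tfrac14|z-z_0|+Ce^{-\eps m}.\]
On the other hand, by (R2), $w_0$ is within $\frac14|z-z_0|$ of a vector of $W'$ of length $|z-z_0|$. Taking $\xi$ in the direction of that vector gives $\langle w_0,\xi\rangle\ge\frac34|z-z_0|$. Hence $|z-z_0|\le Ce^{-\eps m}$, and $\Leb Z\le Ce^{-\eps Mm}$. Now \eqref{fast} follows from \eqref{pieces} and \eqref{params}.
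\end{proof}

We also need a simpler estimate for one point.

\begin{lemma}\label{onepoint}
Fix the noise after time $0$, a set of times $G\subset[0,m]$ containing $0$ and $m$, and points $a_t\in X$. Consider the event that $0$ is ready, that $G$ is the set of good times in $[0,m]$, that $\|x_t-a_t\|\le2\rho_t$ for $t\in G\setminus\{m\}$, and that $\|x_m-a_m\|\le1$. Its conditional probability is at most $Ce^{-(L-2\eps)m}$.
\end{lemma}

\begin{proof}
Reduce to a small ball as in Step 1, using the last requirement in (R2). Any two paths in the event follow each other. Apply Lemma~\ref{cones}(b) with $q=1$ and $k=k_-$. The set $\Phi(Z)$ has bounded diameter.
\end{proof}

\subsection{From separation times to dimension}\label{secend}
Below, $J$ and $T$ have the form $2^iN$, with $8N\le J\le T$. Constants do not depend on them. Let $\nu_T$ be the conditional law of the whole path given $(\eta_n)_{n>-T}$. Let $\by$ have law $\nu_T$, conditionally independent of $\bx$, and put $v_t=y_t-x_t$. The two paths use the same noise after time $-T$. For $t\ge-T$, the noise after $t$ is independent of both paths up to time $t$. So Proposition~\ref{twopoint} applies to them after a shift.

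Let $\Omega_T$ be the set of paths such that $-T$ is ready and, for each $n\ge1$, at most $\beta n$ of the times $0,-N,\dots,-(n-1)N$ are not ready. By \eqref{ready} and the maximal inequality, $\PP(\Omega_T)\ge1-\eps$. On $\Omega_T$, time $0$ is good, and the last good time not exceeding $-J/2$ is at least $-5J/8$.

For $\bx\in\Omega_T$, put $\vartheta_t=\rho_t$ if $t$ is good, and $\vartheta_t=\delta$ otherwise. Let $U_J(\bx)$ be the set of paths $\by$ that have the same good times and the same ready times as $\bx$ in $[-J,0]$, and satisfy
\begin{equation}\label{record}
\|v_t\|\le\vartheta_t\quad\text{whenever }t\in[-J,-N]\text{ and }t+N\text{ is not ready}.
\end{equation}
For $\by\in U_J(\bx)$ and $t\in[-J,-N]$, it follows that
\begin{equation}\label{consequence}
\|v_t\|>\delta\ \Longrightarrow\ t+N\text{ is ready},\qquad
t\text{ good and }\|v_t\|\le2\delta\ \Longrightarrow\ \|v_t\|\le2\rho_t.
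\end{equation}

\begin{lemma}\label{kraft}
Let $\mathsf d(\bx,\by)=\max_{t\in I}\|v_t\|$ for a set of times $I\subset[-T,0]$, and let $r>0$. For all $\bx\in\Omega_T$ outside a set of probability at most $e^{-\eps J}$,
\[\nu_T\{\by:\mathsf d(\bx,\by)\le r\}\le Ce^{3\eps J}\,\nu_T\{\by\in U_J(\bx):\mathsf d(\bx,\by)\le2r\}.\]
\end{lemma}

\begin{proof}
Fix the noise after $-T$. We first partition $\Omega_T$ into $n_0\le Ce^{2\eps J}$ sets $Q$, with $Q\subset U_J(\bx)$ for each $\bx\in Q$. Record which times in $[-J,0]$ are good and which are ready. This has at most $3^{J/N+1}\le3e^{\eps J}$ outcomes. Then, for each time $t$ in \eqref{record}, record $x_t\in\varphi^{t+T}(Y)$ to within $\vartheta_t$.

At most $2\beta J/N$ times in $[-J,0]$ are not ready, so the sum of $\log(1/\vartheta_t)$ over the recorded times is at most $4\beta C_1J$. By \eqref{gaps} at time $-T$, we have $\vartheta_t\ge e^{-C_1(N+4\beta(t+T))}$. Since $8\beta C_1\le c_0$, the bound \eqref{box} applies unless $t+T\le C$. For those boundedly many times, $\vartheta_t$ is bounded below, and we use the compactness of $Y$. The positions thus have at most $Ce^{4d\beta C_1J}\le Ce^{\eps J}$ outcomes.

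Let $Q'$ be the set of $\bx\in Q$ for which the closed balls of $\mathsf d$ satisfy
\[\nu_T(B(\bx,r))>n_0e^{\eps J}\nu_T(B(\bx,2r)\cap Q).\]
Choose a maximal family in $Q'$ with mutual distances greater than $2r$. Its $r$-balls are disjoint, and its $2r$-balls cover $Q'$. Hence $\nu_T(Q')\le(n_0e^{\eps J})^{-1}$. Sum over $Q$.
\end{proof}

\begin{proof}[\rm\bf Proof of Theorem~\ref{criterion}]
It remains to bound the lower limit from below.

\smallskip
{\it Step 1: pairs that stay close for a long time.} Put
\[f_J(\bx)=\nu_T\{\by:\|v_t\|\le\delta\text{ for all }t\in[-J,-J/2]\}.\]
We claim that, for large $J_0$ and outside a subset of $\Omega_T$ whose probability tends to zero as $J_0\to\infty$, uniformly in $T$,
\begin{equation}\label{fJ}
f_J\le e^{-LJ/12}\qquad\text{for all }J_0\le J\le T.
\end{equation}
Let $t_*$ be the last good time not exceeding $-J/2$.

For $J=T$, apply Lemma~\ref{kraft}. By \eqref{consequence}, the paths $\by$ on its right side belong to the event of Lemma~\ref{onepoint}, shifted to start at $-T$, with $a_t=x_t$ and $m=t_*+T\ge3T/8$. So $f_T\le Ce^{3\eps T}e^{-3(L-2\eps)T/8}\le e^{-LT/12}$, outside a set of probability $e^{-\eps T}$.

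For $J<T$, apply Lemma~\ref{kraft} with $U_{2J}$. Consider $\by\in U_{2J}(\bx)$ with $\|v_t\|\le2\delta$ on $[-J,-J/2]$. Either $\by$ is counted in $f_{2J}$, or there is a last $t\in[-2J,-J]$ with $\|v_t\|>\delta$. In the second case, \eqref{consequence} shows that the event $\mathcal E(m,2\delta)$ occurs, shifted to start at $t+N$, with $m=t_*-t-N\ge J/4$. We sum \eqref{tp1}, with $k=k_-$, over the possible values of $t$ and $t_*$. The expected $\nu_T$-mass of the second case, on $\Omega_T$, is then at most $CJ^2e^{-LJ/5}$. By Markov's inequality,
\[f_J\le Ce^{6\eps J}\big(f_{2J}+e^{-LJ/6}\big)\]
outside a set of probability at most $e^{-2\eps J}+CJ^2e^{-LJ/30}$. Downward induction on $J$ proves \eqref{fJ}.

\smallskip
{\it Step 2: small balls.} Let $r=2^{-n}$ with $n$ large, and let $J$ be the least admissible number with $J\ge12DL^{-1}\log(1/r)$. Suppose $J\le T$, and apply Lemma~\ref{kraft} with $I=\{0\}$. Consider $\by\in U_J(\bx)$ with $\|v_0\|\le2r$. Either $\by$ is counted in $f_J$, or there is a last $t\in[-J,-N]$ with $\|v_t\|>\delta$. In the second case a shift of $\mathcal E(-t-N,2r)$ occurs. By \eqref{tp2}, the expected mass of this case is at most $CJe^{O(\eps)J}r^D$. Use Markov's inequality with the factor $e^{\eps J}$, together with \eqref{fJ} and $J\le24DL^{-1}\log(1/r)$. We obtain
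\[\nu_T\{\by:\|v_0\|\le r\}\le r^{D-c_1\eps},\]
with $c_1$ independent of $\eps$. The additional exceptional set has probability at most $2e^{-\eps J}$, which is summable in $n$.

\smallskip
{\it Step 3: passage to the limit.} The law of $y_0$ under $\nu_T$ is $(\varphi_\omega^{-T,0})_*\mu$, which converges weakly to $\mu_\omega$ almost surely. If the $\mu_\omega$-measure of an open ball exceeds a given number, the same is true of these laws for all large $T$. Fatou's lemma and Step 2 give
\[\PP\big(\exists n\ge n_1:\ \mu_\omega(B(x_0,2^{-n}))>2^{-n(D-c_1\eps)}\big)\le\eps+o(1)\qquad(n_1\to\infty).\]
Thus the lower limit is at least $D-c_1\eps$ with probability at least $1-\eps$. Let $\eps\to0$.
\end{proof}

\section{Linearized dynamics of Schr\"odinger equations}\label{secAC}

Write $\cN(u)=|u|^{p-1}u$, so that
\begin{equation}\label{DN}
D\cN(u)w=\tfrac{p+1}2|u|^{p-1}w+\tfrac{p-1}2|u|^{p-3}u^2\bar w.
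\end{equation}
The linearization of \eqref{NLS} around $u$ is
\begin{equation}\label{lin}
w_t=iw_{xx}-aw-iD\cN(u)w.
\end{equation}
It is shown in \cite{CXZ} that, after a phase shift, its flow differs from the damped linear flow by a smoothing operator. We need to identify the non-compact part exactly, which requires averaging the damping as well.

\begin{proposition}\label{propAC}
Let $u\in C([0,1];H^1)$. The time-one map of \eqref{lin} on $H^1$ has the form $e^{-\alpha}e^{i\gamma}e^{i\partial_x^2}+\mathcal C$, with $\gamma\in\R$ and $\mathcal C$ compact.
\end{proposition}

\begin{proof}
Write \eqref{lin} as $w_t=iw_{xx}+m(t)w+bw+c\bar w$, where $b,c\in C([0,1];H^1)$ and $b$ has zero spatial mean. Then $\operatorname{Re}m=-\alpha$. The function $\tilde w=e^{-it\partial_x^2}w$ solves $\tilde w_t=(m(t)+\mathcal B(t))\tilde w$, where
\[\mathcal B(t)f=e^{-it\partial_x^2}\Big(b\,e^{it\partial_x^2}f+c\,\overline{e^{it\partial_x^2}f}\Big).\]
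The operators $\mathcal B(t)$ are uniformly bounded on $H^1$.

We claim that $\int_s^{s'}\mathcal B(t)\,dt$ is compact. By approximation in operator norm, we may assume that $b$ and $c$ are time-independent multiples of $e^{inx}$, with $n\ne0$ in the case of $b$. The first term maps the mode $l$ to the mode $l+n$, with the factor $\int_s^{s'}e^{it((l+n)^2-l^2)}dt$. The second maps it to the mode $n-l$, with the factor $\int_s^{s'}e^{it((n-l)^2+l^2)}dt$. Both factors tend to zero as $|l|\to\infty$, and the claim follows.

The propagator $V(t,s)$ of the equation for $\tilde w$ is Lipschitz in $s$ in operator norm, and
\[V(1,0)-e^{\int_0^1m}=\int_0^1V(1,t)\,\mathcal B(t)\,e^{\int_0^tm}\,dt.\]
Replace the two outer factors by step functions of $t$. This exhibits the right side as a norm limit of compact operators.
\end{proof}

\section{Geometric control of pairs}\label{seccontrol}

Let $S\colon H^1\times E\to H^1$ be the time-one map of \eqref{NLS}.

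\begin{proposition}\label{proppair}
Let $\zeta\in E$ be bounded and observable, and let $u_0\neq\tilde u_0$ belong to $H^3$. Then the operator $g\mapsto(D_\zeta S(u_0,\zeta)g,D_\zeta S(\tilde u_0,\zeta)g)$ has dense image in $H^1\times H^1$.
\end{proposition}

Steps 1 and 2 below adapt the Agrachev--Sarychev method \cite{AS}, in the form used in \cite{KNS,CXZ} for one solution. Step 3 separates the two solutions.

\begin{proof}
Let $u,\tilde u\in C([0,1];H^3)$ be the solutions. Suppose that $(\phi,\tilde\phi)\in H^{-1}\times H^{-1}$ annihilates the image. Let $\psi\in C([0,1];H^{-1})\cap C^1([0,1];H^{-3})$ solve
\begin{equation}\label{adj}
\psi_t=i\psi_{xx}+a\psi-iD\cN(u)\psi,\qquad\psi(1)=i\phi,
\end{equation}
and define $\tilde\psi$ in the same way from $\tilde u,\tilde\phi$. Since $D\cN(u)$ is symmetric, $\langle w,-i\psi\rangle$ is constant for solutions $w$ of \eqref{lin}. Duhamel's formula therefore gives $\int_0^1\langle g,\psi+\tilde\psi\rangle\,dt=0$ for all $g\in E$.

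For a polynomial $Q$ in $u,\bar u$ with smooth $x$-dependent coefficients, put
\[[Q](t)=\langle\psi(t),Q(u(t))\rangle+\langle\tilde\psi(t),Q(\tilde u(t))\rangle.\]
We have just seen that $[\chi]\equiv0$ for $\chi\in\cH$.

\smallskip
{\it Step 1: two rules.} Both $u_t+i\zeta$ and $\tilde u_t+i\zeta$ belong to $C([0,1];H^1)$. Hence every $[Q]$ is Lipschitz, and its derivative is a continuous function plus $[DQ\cdot h](t)$, evaluated at $h=-i\zeta(t)$. Observability gives
\begin{equation}\label{rule1}
[Q]\equiv0\quad\Longrightarrow\quad[DQ\cdot h]\equiv0\ \text{ for all }h\in\cH.
\end{equation}
If $\chi$ is smooth and independent of $u$, then differentiating with \eqref{adj} gives
\begin{equation}\label{rule2}
[\chi]\equiv0\quad\Longrightarrow\quad[-i\chi_{xx}+a\chi+D\cN(u)(i\chi)]\equiv0.
\end{equation}

{\it Step 2: saturation.} Suppose $[\chi]\equiv0$ for all $\chi\in\mathbb Ce^{ilx}$. Apply \eqref{rule2}, and then \eqref{rule1} $p-1$ times with $h=e^{ikx}$, $k\in\{0,1\}$. By homogeneity, $[D\cN(h)(i\chi)]\equiv0$. In view of \eqref{DN}, we get $[\chi]\equiv0$ for all $\chi\in\mathbb Ce^{i(2k-l)x}$. The maps $l\mapsto-l$ and $l\mapsto2-l$ generate $\Z$ from $\{0,1\}$. Thus $[\chi]\equiv0$ for all trigonometric polynomials $\chi$, that is, $\tilde\psi=-\psi$.

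\smallskip
{\it Step 3: separation of the pair.} Let $\chi_0$ be a real trigonometric polynomial, and let $c$ be a complex constant with $|c|=1$. Apply \eqref{rule2} with $i\chi=c\chi_0$, and then \eqref{rule1} $p-2$ times with $h=c$. The result is $[\chi_0D\cN(c)u]\equiv0$. With $v=u-\tilde u$, this reads
\[\big\langle\psi,\ \chi_0\big(\tfrac{p+1}2v+\tfrac{p-1}2c^2\bar v\big)\big\rangle=0.\]
Varying $c$ and $\chi_0$, we obtain $v(t)\psi(t)=0$ for every $t$. The function $v$ is continuous and not identically zero. So $\psi$ vanishes on a non-empty open rectangle in $(0,1)\times\T$. Lemma~\ref{ucp} gives $\psi=0$, and hence $\phi=\tilde\phi=0$.
\end{proof}

Taking $\tilde\psi=0$ in Steps 1 and 2 shows that $D_\zeta S(u_0,\zeta)$ has dense image, which was proved in \cite{CXZ}.

\section{The dimension formula for NLS equations}\label{secNLS}

We use the following facts from \cite[Sections 3 and 5]{CXZ}, valid under $(\mathbf{S1})$ and $(\mathbf{S2})$. Equation \eqref{NLS} is globally well posed in $H^s$ for $s\ge1$. The map $S$ is smooth, with derivatives bounded on bounded sets. The invariant measure $\mu$ is unique, hence ergodic, and $Y=\supp\mu$ is a compact subset of $H^1$ contained in $H^3$.

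\begin{proof}[\rm\bf Proof of the Main Theorem]
We apply Theorem~\ref{criterion} with $X=H^1(\T)$.

\smallskip\noindent{\bf Verification of $(\mathbf{H1})$.} Solutions of \eqref{lin}, and differences of solutions starting in $Y$, satisfy linear equations $w_t=iw_{xx}+bw+c\bar w$, with $b,c$ bounded in $C([0,1];H^1)$. Such equations are well posed in $H^1$ in both time directions, with uniform bounds.

\smallskip\noindent{\bf Verification of $(\mathbf{H2})$.} This follows from Proposition~\ref{propAC}, because $e^{i\gamma}e^{i\partial_x^2}$ is an isometry of $H^1$.

\smallskip\noindent{\bf Verification of $(\mathbf{H3})$ and $(\mathbf{H4})$.} Since $Y\subset H^3$ and the noise is almost surely bounded and observable, Section~\ref{seccontrol} gives $(\mathbf{H3})$. Hypothesis $(\mathbf{H4})$ and the compactness of $K$ follow from $(\mathbf{S2})$.
\end{proof}

\appendix
\section{Unique continuation for rough solutions}

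The weighted estimate below is that of Kenig, Ponce and Vega \cite{KPV}. We include the argument because our solution has negative regularity.

\begin{lemma}\label{ucp}
Let $b,c\in C([0,1];H^1(\T))$, and let $\psi\in C([0,1];H^{-1}(\T))$ solve $i\psi_t+\psi_{xx}=b\psi+c\bar\psi$. If $\psi$ vanishes on a non-empty open rectangle $I\times O$, then $\psi=0$.
\end{lemma}

\begin{proof}
Cut the circle at a point of $O$ and extend $\psi$ by zero. We obtain a solution on $I\times\R$, supported in a fixed compact interval in $x$. Suppose it is non-zero. Then $\psi(t)\ne0$ for all $t$, and $r(t)=\max\supp\psi(t)$ is bounded.

For a quadratic polynomial $\gamma(t)$, put $w(t,x)=e^{i\gamma'(t)x/2}\psi(t,x-\gamma(t))$. This function solves an equation of the same form, with the extra potential $-\gamma''x/2-\gamma'^2/4$. After a cutoff outside the support, all potentials are bounded multipliers of $H^{-1}(\R)$. For $\lambda>0$, the Fourier transform of $w_\lambda=e^{\lambda x}w$ satisfies
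\[\partial_t\widehat w_\lambda=\big(i(\lambda^2-\xi^2)+2\lambda\xi\big)\widehat w_\lambda+\widehat G_\lambda,\qquad\|G_\lambda\|_{H^{-1}}\le C\|w_\lambda\|_{H^{-1}},\]
with $C$ independent of $\lambda$. Solve forward in time for $\xi\le0$ and backward for $\xi>0$. If $\tau$ is small, depending only on the potentials and on the $C^2$ norm of $\gamma$, then
\[\sup_{|t-s|\le\tau}\|w_\lambda(t)\|_{H^{-1}}\le2\|w_\lambda(s-\tau)\|_{H^{-1}}+2\|w_\lambda(s+\tau)\|_{H^{-1}}.\]
Letting $\lambda\to\infty$ and testing against functions supported to the right of both end supports, we find
\begin{equation}\label{qc}
(r+\gamma)(s)\le\max_\pm\,(r+\gamma)(s\pm\tau).
\end{equation}

Let $t_0$ be the midpoint of $I$, and put $g(t)=r(t)-A(t-t_0)^2$. Take $A$ so large that $g\le g(t_0)-1$ outside the middle half of $I$. For $s$ in that middle half, apply \eqref{qc} with $\gamma(t)=-A(t-t_0)^2-(t-s)^2$. The number $\tau\in(0,1)$ can be chosen independently of $s$. We get $g(s)\le\sup_Ig-\tau^2$, and this now holds for every $s\in I$. That is a contradiction.
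\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Agrachev and A. Sarychev, Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing, {\it Comm. Math. Phys.} 265 (2006).

\bibitem{Bl} A. Blumenthal, A volume-based approach to the multiplicative ergodic theorem on Banach spaces, {\it Discrete Contin. Dyn. Syst.} 36 (2016).

\bibitem{BY} A. Blumenthal and L.-S. Young, Entropy, volume growth and SRB measures for Banach space mappings, {\it Invent. Math.} 207 (2017).

\bibitem{CXZ} Y. Chen, S. Xiang and Z. Zhang, Exponential mixing for nonlinear Schr\"odinger equations perturbed by bounded degenerate noise, arXiv:2604.05911.

\bibitem{CXZZ} Y. Chen, S. Xiang, Z. Zhang and J.-C. Zhao, Exponential mixing for the randomly forced NLS equation, arXiv:2506.10318.

\bibitem{KdV} Y. Chen, S. Xiang, Z. Zhang and J.-C. Zhao, Exponential mixing for Korteweg--de Vries equation with localized noise, arXiv:2608.01863.

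\bibitem{CF} P. Constantin and C. Foias, Global Lyapunov exponents, Kaplan--Yorke formulas and the dimension of the attractors for 2D Navier--Stokes equations, {\it Comm. Pure Appl. Math.} 38 (1985).

\bibitem{De} A. Debussche, Hausdorff dimension of a random invariant set, {\it J. Math. Pures Appl.} 77 (1998).

\bibitem{FKYY} P. Frederickson, J. Kaplan, E. Yorke and J. Yorke, The Liapunov dimension of strange attractors, {\it J. Differential Equations} 49 (1983).

\bibitem{Gh} J.-M. Ghidaglia, Finite dimensional behavior for weakly damped driven Schr\"odinger equations, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 5 (1988).

\bibitem{JPS} T. Jordan, M. Pollicott and K. Simon, Hausdorff dimension for randomly perturbed self affine attractors, {\it Comm. Math. Phys.} 270 (2007).

\bibitem{KY} J. Kaplan and J. Yorke, Chaotic behavior of multidimensional difference equations, in {\it Lecture Notes in Math.} 730, Springer, 1979.

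\bibitem{KPV} C. Kenig, G. Ponce and L. Vega, On unique continuation for nonlinear Schr\"odinger equations, {\it Comm. Pure Appl. Math.} 56 (2003).

\bibitem{KNS} S. Kuksin, V. Nersesyan and A. Shirikyan, Exponential mixing for a class of dissipative PDEs with bounded degenerate noise, {\it Geom. Funct. Anal.} 30 (2020).

\bibitem{Led} F. Ledrappier, Some relations between dimension and Lyapounov exponents, {\it Comm. Math. Phys.} 81 (1981).

\bibitem{LY} F. Ledrappier and L.-S. Young, Dimension formula for random transformations, {\it Comm. Math. Phys.} 117 (1988).

\bibitem{LS} Z. Li and L. Shu, The metric entropy of random dynamical systems in a Hilbert space: characterization of invariant measures satisfying Pesin's entropy formula, {\it Discrete Contin. Dyn. Syst.} 33 (2013).

\bibitem{LLL} Z. Lian, R. Liu and K. Lu, Unique ergodicity for the projective process of the 2D Navier--Stokes equation with nondegenerate noise, arXiv:2608.18075.

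\bibitem{LL} Z. Lian and K. Lu, Lyapunov exponents and invariant manifolds for random dynamical systems in a Banach space, {\it Mem. Amer. Math. Soc.} 206 (2010).

\bibitem{LX} P.-D. Liu and J.-S. Xie, Dimension of hyperbolic measures of random diffeomorphisms, {\it Trans. Amer. Math. Soc.} 358 (2006).

\bibitem{LiuLu} R. Liu and K. Lu, Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise, arXiv:2608.28459.

\bibitem{LLS} R. Liu, K. Lu and L. Shi, Polynomial mixing for the 3D damped cubic nonlinear Schr\"odinger equation with degenerate noise, arXiv:2609.08645.

\bibitem{Ma} R. Ma\~n\'e, A proof of Pesin's formula, {\it Ergodic Theory Dynam. Systems} 1 (1981).

\bibitem{PR} S. Punshon-Smith and T. Rosati, Unique ergodicity of projective cocycles over the 2D stochastic Navier--Stokes equations, arXiv:2609.01697.

\bibitem{Ru} D. Ruelle, Characteristic exponents and invariant manifolds in Hilbert space, {\it Ann. of Math.} 115 (1982).

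\bibitem{Th87} P. Thieullen, Fibr\'es dynamiques asymptotiquement compacts. Exposants de Lyapounov. Entropie. Dimension, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 4 (1987).

\bibitem{Th92} P. Thieullen, Entropy and the Hausdorff dimension for infinite-dimensional dynamical systems, {\it J. Dynam. Differential Equations} 4 (1992).

\end{thebibliography}

\end{document}
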